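\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\PSH}{\textup{PSH}}
\newcommand{\Ric}{\textup{Ric}\,}
\newcommand{\vol}{\textup{vol}}
\newcommand{\Fut}{\textup{Fut}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Xr}{X_{\textup{reg}}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{Equality in the complex Pr\'ekopa theorem and K\"ahler--Einstein currents in big classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(X,\Delta)$ be a compact K\"ahler klt pair with big anticanonical class. We show that Berndtsson's convex functional is affine along a subgeodesic only if the subgeodesic comes from the flow of a holomorphic vector field. The potentials may have arbitrary integrable singularities. As applications, K\"ahler--Einstein currents in a big class, twisted by a positive current, are unique up to automorphisms, and their existence is equivalent to a stability condition tested on divisors. For a strictly positive twist this condition is $\delta>1$, which settles a problem of Darvas and Zhang.
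\end{abstract}

\section{Introduction and main results}

Let $X$ be a connected compact normal K\"ahler space of dimension $n$, and let $\Delta$ be an effective $\mathbb R$-divisor such that $(X,\Delta)$ is klt. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. If a measure on $\Xr$ has the form $e^{-w}d\lambda$ in holomorphic coordinates, with $d\lambda$ the Lebesgue measure, we call $w$ its weight and $dd^cw$ its Ricci current. A smooth metric on $K_X+\Delta$ determines a finite measure $\mu$, the adapted measure, with
$$\Ric\mu=\chi+[\Delta],$$
where $\chi$ is a smooth form representing $-c_1(K_X+\Delta)$.

Write $\chi=\theta+\eta$, where $\theta$ is a smooth form representing a big class. Fix $\psi\in\PSH(X,\eta)$ with $e^{-\psi}\in L^1(\mu)$, so that $\eta_\psi:=\eta+dd^c\psi\geq0$. The current $\theta_u=\theta+dd^cu$ is a \emph{twisted K\"ahler--Einstein (KE) current} if $u\in\PSH(X,\theta)$ has minimal singularities and, after adding a constant to $u$,
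\begin{equation}\label{KE}
\theta_u^n=e^{-u-\psi}\mu .
\end{equation}
Geometrically this says $\Ric\theta_u^n=\theta_u+[\Delta]+\eta_\psi$. We call $u$ a KE potential.

For a prime divisor $E$ over $X$, let $\nu(\cdot,E)$ be the generic Lelong number along $E$, let $A(E)$ be the log discrepancy with respect to $(X,\Delta)$, and put $A_\psi(E)=A(E)-\nu(\psi,E)$. With $T(E)$ the pseudoeffective threshold of $\{\theta\}$ along $E$, one defines
$$S(E)=\frac1{\vol\{\theta\}}\int_0^{T(E)}\vol(\{\theta\}-\tau E)\,d\tau,\qquad \delta_\psi=\inf_E\frac{A_\psi(E)}{S(E)}.$$
Darvas and Zhang proved that \eqref{KE} is solvable if $\delta_\psi>1$ \cite{dz1,dz2}. In the introduction of \cite{dz2} they pose the converse as an open problem: they expect $\delta_\psi>1$ to be necessary when $\eta_\psi$ is strictly positive.

The obstacle is uniqueness. On Fano manifolds uniqueness up to automorphisms is the theorem of Bando and Mabuchi \cite{bm}. Berndtsson \cite{br} derived it from a complex version of Pr\'ekopa's theorem: along a subgeodesic $t\to\phi_t\in\PSH(X,\chi)$ the function
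$$F(t)=-\log\int_Xe^{-\phi_t}d\mu$$
is convex, and it is affine only if the curve comes from a holomorphic vector field. The convexity holds for very general singular metrics \cite{bp}. The equality case was proved in \cite{br} for bounded potentials, allowing a fixed singular twist under additional hypotheses, and it was extended to log Fano pairs in \cite{bbegz}. For general twists or big classes, the converse theorems of Berman--Boucksom--Jonsson \cite{bbj} (ample classes) and Dervan--Reboulet \cite{dere} (big anticanonical class) take uniqueness as a hypothesis. In the untwisted algebraic case, Xu \cite{xu} reduces stability questions to log Fano pairs by finite generation. Further partial progress is mentioned in \cite{dz2}, in a work cited there as [DZZ], which we have not been able to consult.

Our first result is the equality case with no assumption on the singularities beyond finiteness of $F$. We denote by $\mu_t$ the probability measure $e^{F(t)-\phi_t}\mu$.

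\begin{maintheorem}[Theorem \ref{rigidity}]\label{A}
Suppose $\{\chi\}$ is big and $(\alpha,\beta)\ni t\to\phi_t\in\PSH(X,\chi)$ is a subgeodesic along which $F$ is finite and affine. Then there is a unique holomorphic vector field $\xi$ on $X$ whose complex flow $g_s$ satisfies
$$(g_s)_*\mu_t=\mu_{t+2\re s}$$
whenever both sides are defined. Moreover, $\partial_s+\xi$ lies in the kernel of the current $\chi+[\Delta]+dd^c_{s,x}\phi_{2\re s}(x)$.
\end{maintheorem}

The symmetries of \eqref{KE} are described by the complex Lie algebra
$$\mathfrak g=\{\xi\in H^0(X,T_X):\ \iota_\xi\eta_\psi=0\ \textup{ and }\ \iota_\xi[\Delta]=0\ \textup{ on }\Xr\}.$$
Let $G\subset\textup{Aut}(X)$ be the corresponding connected Lie subgroup. By Cartan's formula, $G$ preserves $\eta_\psi$ and $\Delta$. Theorem \ref{A} gives the theorems of Bando--Mabuchi and Matsushima in big classes.

\begin{maintheorem}[Theorem \ref{uniqueness}]\label{B}
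If a twisted KE current exists, then $G$ acts transitively on the set of all such currents, and the Lie algebra $\mathfrak g$ is reductive.
\end{maintheorem}

With uniqueness available, we can say exactly when $\delta_\psi>1$ is necessary.

\begin{maintheorem}[Theorem \ref{delta}]\label{C}
We have $\delta_\psi>1$ if and only if a twisted KE current exists and $\mathfrak g=0$. If such a current exists and $\mathfrak g\neq0$, then $\delta_\psi=1$. In particular, if $\eta_\psi$ dominates a K\"ahler form on some non-empty open set, then \eqref{KE} is solvable if and only if $\delta_\psi>1$, and the solution is unique.
\end{maintheorem}

The last sentence answers the problem from \cite{dz2}. As recalled above, existence under $\delta_\psi>1$ is due to Darvas and Zhang.

When $\mathfrak g\neq0$ the invariant $\delta_\psi$ alone does not decide existence, and one has to work modulo $G$. Let $AM$ be the Aubin--Mabuchi energy, $\cD$ the Ding functional and $\Fut$ the Futaki character of $G$. Let $d_G(u)$ be the $d_1$-distance from the orbit of $u$ to a fixed base point. Each divisor $E$ gives rise to a geodesic ray $t\to r^E_t$, and we set
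$$\|E\|_G=\liminf_{t\to\infty}\frac{d_G(r^E_t-tS(E))}{t}.$$
The precise definitions are in Sections 2 and 5. For trivial $G$ this slope is comparable to $S(E)$.

\begin{maintheorem}[Theorem \ref{ytd}]\label{D}
The following are equivalent.
\begin{enumerate}
\item[(i)] A twisted KE current exists.
\item[(ii)] There are $\e,C>0$ such that $\cD(u)\geq\e\, d_G(u)-C$ whenever $AM(u)=0$.
\item[(iii)] $\Fut=0$, and there is $\e>0$ such that $A_\psi(E)-S(E)\geq\e\|E\|_G$ for all prime divisors $E$ over $X$.
\end{enumerate}
\end{maintheorem}

For Fano manifolds and log Fano pairs, the equivalence of (i) and (ii) is due to Darvas--Rubinstein \cite{dr} and Darvas \cite{da2}. Condition (iii) is modeled on the reduced norms of Hisamoto \cite{hi} and on the valuative criterion of C. Li for log Fano pairs \cite{li}.

Our method comes from the work of Darvas on weak geodesic rays \cite{da1}, which is closely related to that of Ross and Witt Nystr\"om \cite{rwn}. In \cite{da1} rays are built as limits of segments from cutoffs of the form $\max(u-t,v)$. They are normalized using the linearity of the supremum, and studied through the slope of $AM$ and the singularities of their Legendre transforms. We use this circle of ideas twice.

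First, Legendre duality exhibits any subgeodesic as an increasing limit of cutoffs with finitely many terms, $\max_j(v_j+t\tau_j)$. Such a curve can be smoothed on a Zariski open set that does not depend on $t$. Using bigness, we can also make its curvature at least $\e\omega$, while changing $F$ by only $O(\e)$. Berndtsson's computation then yields vector fields with $\e\|\xi\|^2+\|\bar\partial\xi\|^2=O(\e)$. Because the two rates match, these fields stay bounded and become holomorphic in the limit. No uniform estimate for the $\bar\partial$-equation with singular weights is needed.

Second, if Theorem \ref{D}(ii) fails we construct a ray from segments. The singularities of its Legendre transform then provide divisors that violate (iii).

\section{Preliminaries}

\subsection{Conventions}

We fix a functorial resolution $Y\to X$. Thus $Y$ is a compact K\"ahler manifold containing $\Xr$ as a Zariski open set, and automorphisms of $X$ lift to $Y$. By normality, pullback identifies $\PSH(X,\theta)$ with $\PSH(Y,\theta)$, and similarly for the other forms. All pluripotential theory takes place on $Y$, and $L^1$ convergence refers to a smooth volume form on $Y$.

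By the klt condition, $\mu$ has $L^q$ density on $Y$ for some $q>1$. Hence for each quasi-psh function $\rho$ we have $e^{-c\rho}\in L^1(\mu)$ for small $c>0$. Since $\Delta\geq0$, the density of $\mu$ is locally bounded below by a positive constant on $\Xr$.

Let $\mathfrak h$ be the space of holomorphic vector fields on $\Xr$. By normality this is the Lie algebra of $\textup{Aut}(X)$, so it is finite dimensional. Each $\xi\in\mathfrak h$ has a flow $g_s\in\textup{Aut}(X)$, $s\in\mathbb C$, with $\partial_s(f\circ g_s)=(\xi f)\circ g_s$.

A curve $(\alpha,\beta)\ni t\to\phi_t\in\PSH(X,\chi)$ is a \emph{subgeodesic} if $(s,x)\to\phi_{2\re s}(x)$ is $\chi$-psh on the product of a strip with $Y$. No boundedness is assumed. The substitution $t=s+\bar s$ turns both $\partial_s$ and $\partial_{\bar s}$ into $\partial_t$. For $x$ outside a pluripolar set, $t\to\phi_t(x)$ is finite and convex. Consequently $t\to\phi_t$ is locally Lipschitz with values in $L^1$, and the right derivative $\dot\phi_t$ is increasing in $t$ and locally bounded in $L^1$.

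\subsection{Integrability}

We need the following form of the openness theorem of Guan--Zhou \cite{gzh} and of the Demailly--Koll\'ar continuity theorem.

\begin{theorem}\textup{\cite[Theorem 1.1]{dz2}}\label{DK}
Suppose $\phi_j,\phi\in\PSH(X,\chi)$, $\phi_j\to\phi$ in $L^1$, and $e^{-\phi}\in L^1(\mu)$. Then $e^{-\phi}\in L^p(\mu)$ for some $p>1$, and $e^{-\phi_j}\to e^{-\phi}$ in $L^1(\mu)$. In particular $e^{-\phi_j}\in L^1(\mu)$ for large $j$.
\end{theorem}

Lelong numbers are normalized by $\nu(\log|z|^2,\{z=0\})=1$. The valuative criterion of \cite[Appendix B]{bbj}, applied on a log resolution, says that a quasi-psh function $\phi$ satisfies $e^{-\phi}\in L^1(\mu)$ if and only if $\sup_E\nu(\phi,E)/A(E)<1$. Taking $\phi=\psi$ gives $cA\leq A_\psi\leq A$ for some $c>0$. Taking $\phi=u+\psi$ with $u\in\PSH(X,\theta)$ then gives
\begin{equation}\label{val}
\cL(u):=-\log\int_Xe^{-u-\psi}d\mu>-\infty\quad\Longleftrightarrow\quad\sup_E\frac{\nu(u,E)}{A_\psi(E)}<1 .
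\end{equation}

\subsection{The finite energy space}

Let $V_\theta$ be the largest non-positive $\theta$-psh function. A potential $u$ has minimal singularities if $u-V_\theta$ is bounded. On such potentials the Aubin--Mabuchi energy is determined by $AM(V_\theta)=0$ and
\begin{equation}\label{cocycle}
AM(v)-AM(u)=\frac1{(n+1)\vol\{\theta\}}\sum_{j=0}^n\int_X(v-u)\,\theta_u^j\wedge\theta_v^{n-j},
\end{equation}
where the products are non-pluripolar. It extends to $\PSH(X,\theta)$ by decreasing limits, and $\cE^1=\{AM>-\infty\}$. Elements of $\cE^1$ have full mass, that is, $\int_X\theta_u^n=\vol\{\theta\}$. The Ding functional on $\cE^1$ is $\cD=\cL-AM$. We write $P(f)$ for the largest $\theta$-psh function below $f$, and recall the following facts from \cite{begz,bbgz,ddl2}.

\begin{enumerate}
\item[(E1)] $AM$ is increasing, upper semicontinuous in $L^1$, and continuous along decreasing sequences. If $u,v$ have minimal singularities, then $AM(v)-AM(u)\leq\vol\{\theta\}^{-1}\int_X(v-u)\theta_u^n$.
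\item[(E2)] $d_1(u,v)=AM(u)+AM(v)-2AM(P(\min(u,v)))$ is a metric on $\cE^1$, and $|\sup u|\leq C(1+d_1(V_\theta,u))$. Thus a $d_1$-bounded sequence has a subsequence that converges in $L^1$ to an element of $\cE^1$.
\item[(E3)] Potentials $u_0,u_1$ with minimal singularities are joined by a weak geodesic, the largest subgeodesic with boundary values at most $u_0,u_1$. It satisfies $|u_t-u_{t'}|\leq C|t-t'|$, it is a constant speed geodesic for $d_1$, and $AM$ is affine along it.
\item[(E4)] If $u_j,u\in\cE^1$, $u_j\to u$ in $L^1$ and $AM(u_j)\to AM(u)$, then $d_1(u_j,u)\to0$.
\end{enumerate}
To see (E4), note that $v_j=\textup{usc}(\sup_{k\geq j}u_k)$ decreases to $u$, and $d_1(u_j,u)\leq2AM(v_j)-AM(u_j)-AM(u)$.

\begin{lemma}\textup{\cite[Lemma 4.3]{ddl3}}\label{extrap}
Suppose $u\in\PSH(X,\theta)$, $u\leq0$, $b>1$ and $\int_X\theta_u^n>(1-b^{-n})\vol\{\theta\}$. Then there is $v\in\PSH(X,\theta)$ with $v+(b-1)V_\theta\leq bu$.
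\end{lemma}

Put $\sigma(E)=\nu(V_\theta,E)$. Since $T(E)$ is the maximum of $\nu(\cdot,E)$ on $\PSH(X,\theta)$, in the situation of the lemma we have
\begin{equation}\label{lelong}
b\,\nu(u,E)\leq T(E)+(b-1)\sigma(E).
\end{equation}
Letting $b\to\infty$ we recover the fact that $\nu(u,E)=\sigma(E)$ for $u\in\cE^1$. This was proved in \cite{ddl1}, by extending the envelope characterization of full mass from \cite{da1}.

\subsection{The Legendre transform and the ray of a divisor}

The Legendre transform of a subgeodesic over an open interval is $\hat\phi_\tau=\inf_t(\phi_t-t\tau)$. By Kiselman's minimum principle \cite{ki}, each $\hat\phi_\tau$ is either a potential in the same class or identically $-\infty$. It is concave in $\tau$, and $\phi_t=\sup_\tau(\hat\phi_\tau+t\tau)$.

Going in the opposite direction, to a divisor $E$ one attaches
$$P^E_\tau=\sup\{v\in\PSH(X,\theta):v\leq0,\ \nu(v,E)\geq\tau\},\qquad r^E_t=\textup{usc}\Big(\sup_{\tau\leq T(E)}(P^E_\tau+t\tau)\Big),\quad t\geq0.$$
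Clearly $r^E_t\geq V_\theta$ and $\sup r^E_t=tT(E)$. For $0\leq\tau<T(E)$ the mass of $P^E_\tau$ is $\vol(\{\theta\}-\tau E)$. By the Ross--Witt Nystr\"om correspondence in big classes and its energy formula \cite[Section 3]{dz1}, $r^E$ is a geodesic ray with
\begin{equation}\label{slope}
AM(r^E_t)=tS(E).
\end{equation}
Estimates of the following kind are well known (compare \cite{dz1,xu}). We include the proofs.

\begin{lemma}\label{divisor}
\textup{(i)} For each $E$ there is $C$ such that $\cL(r^E_t)\leq tA_\psi(E)+C$ for all $t\geq0$.

\textup{(ii)} There is $c>0$ such that $(1+c)\sigma(E)\leq S(E)\leq(1-c)T(E)$ for all $E$.
\end{lemma}

\begin{proof}
(i) Let $z$ be a local equation of $E$ near a general point. By the maximum principle, $P^E_\tau\leq\tau\log|z|^2+C$ on a smaller neighborhood, uniformly in $\tau\in[0,T(E)]$. So $r^E_t\leq C$ on the part of this neighborhood where $|z|^2<e^{-t}$. Since $e^{-\psi}\mu\geq c|z|^{2A_\psi(E)-2}d\lambda$, that part has mass at least $c'e^{-tA_\psi(E)}$.

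(ii) We drop $E$ from the notation. If $\theta_v$ is a K\"ahler current on $Y$, then $v+c_0V_\theta$ is $\theta$-psh for some $c_0>0$. Hence $T\geq(1+c_0)\sigma$.

For $0\leq\tau\leq\sigma$ we have $\vol(\{\theta\}-\tau E)=\vol\{\theta\}$. For $\tau=(1-y)\sigma+yT$ with $y\in[0,1]$, this volume is at least $(1-y)^n\vol\{\theta\}$, because $\{\theta\}-TE$ is pseudoeffective. For $(\sigma+T)/2<\tau<T$ it is at most $(1-2^{-n})\vol\{\theta\}$, since otherwise \eqref{lelong} would fail for $u=P^E_\tau$ and $b=2$. Integrating,
$$\sigma+\frac{T-\sigma}{n+1}\leq S\leq T-\frac{T-\sigma}{2^{n+1}}.$$
Together with $T\geq(1+c_0)\sigma$ this gives the claim.
\end{proof}

\section{Regularization of subgeodesics}

In this section and the next, $\{\chi\}$ is big and $(\alpha,\beta)\ni t\to\phi_t\in\PSH(X,\chi)$ is a subgeodesic with $e^{-\phi_t}\in L^1(\mu)$ for all $t$. We fix a K\"ahler form $\omega$ on $Y$ and a quasi-psh function $\rho\leq0$ with
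$$\chi+dd^c\rho\geq2\omega .$$
Norms are normalized so that $|\xi|^2_\omega=\sum f_{j\bar k}\xi^j\bar\xi^k$ when $\omega=dd^cf$ locally.

The point of the next result is that the same $\e$ appears in (i) and (iii).

\begin{proposition}\label{approx}
Let $[a,b]\subset(\alpha,\beta)$. There is $C>0$ with the following property. For every small $\e>0$ there are a dense Zariski open set $U_\e\subset Y$, contained in $\Xr\setminus\textup{supp}\,\Delta$, and a function $\phi^\e\in C^\infty(\mathbb R\times U_\e)$ such that:
\begin{enumerate}
\item[(i)] $\chi+dd^c_{s,x}\phi^\e_{2\re s}\geq\e\omega$ on $\mathbb C\times U_\e$.
\item[(ii)] $\dot\phi^\e$ and $\ddot\phi^\e$ are bounded, by a constant depending on $\e$.
\item[(iii)] For $t\in[a,b]$ we have $\phi^\e_t\leq C$ and $\int_X|e^{-\phi^\e_t}-e^{-\phi_t}|\,d\mu\leq C\e$.
\end{enumerate}
\end{proposition}

\begin{proof}
After subtracting a constant, $\phi_t\leq0$ for $t\in[a,b]$. Let $\hat\phi_\tau$ be the Legendre transform over $(a,b)$. It is finite wherever $\phi_a$ is finite, so it belongs to $\PSH(X,\chi)$ for every $\tau$. Enumerate the rational numbers as $\tau_1,\tau_2,\ldots$ and consider the cutoffs
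$$\gamma^k_t=\max_{j\leq k}(\hat\phi_{\tau_j}+t\tau_j).$$
For almost every $x$ they increase to $\phi_t(x)$, uniformly in $t\in[a,b]$ by Dini's theorem. By Theorem \ref{DK} there is $k_0$ with $e^{-\gamma^{k_0}_a}\in L^1(\mu)$. Put $\gamma=\gamma^{k_0}_a-(b-a)\max_{j\leq k_0}|\tau_j|$. Then
$$\gamma\leq\gamma^k_t\leq\phi_t\leq0,\qquad k\geq k_0,\ t\in[a,b].$$
By Theorem \ref{DK} again, $e^{-\gamma}\in L^p(\mu)$ for some $p>1$. H\"older's inequality gives $\e_0\in(0,1)$ such that
\begin{equation}\label{dominant}
\Gamma:=(1+|\gamma|+|\rho|)\,e^{-\gamma-\e_0\rho}\in L^1(\mu).
\end{equation}
For $0<\e<\e_0$ and $t\in[a,b]$, the mean value theorem yields
\begin{equation}\label{linear}
\big|e^{-(1-\e)\phi_t-\e\rho}-e^{-\phi_t}\big|\leq\e\Gamma .
\end{equation}

The functions $v_j=(1-\e)\hat\phi_{\tau_j}+\e\rho$ satisfy $\chi+dd^cv_j\geq2\e\omega$. By Demailly's regularization theorem (\cite{de2}, in the form of \cite[Theorem 3.2]{dp}), each $v_j$ is the limit of a decreasing sequence of quasi-psh functions $v_j^l$ that are smooth outside a proper analytic subset of $Y$ and satisfy $\chi+dd^cv^l_j\geq\e\omega$. We define
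$$\phi^\e_t=\frac1m\log\sum_{j\leq k}\exp\Big(m\big(v^l_j+(1-\e)t\tau_j\big)\Big).$$
Let $U_\e$ be the complement in $\Xr\setminus\textup{supp}\,\Delta$ of the $k$ analytic sets involved. Property (i) holds because each $v_j^l+(1-\e)(s+\bar s)\tau_j$ is $(\chi-\e\omega)$-psh. Property (ii) holds because $|\dot\phi^\e|\leq\max_{j\leq k}|\tau_j|$ and $0\leq\ddot\phi^\e\leq m\max_{j\leq k}\tau_j^2$.

It remains to choose $k\geq k_0$, $l$ and $m$. Let $m\to\infty$, then $l\to\infty$, then $k\to\infty$. For almost every $x$, $\phi^\e_t(x)$ tends to $(1-\e)\phi_t(x)+\e\rho(x)$ uniformly in $t\in[a,b]$, and $e^{-\phi^\e_t}\leq\Gamma$ throughout. By dominated convergence we can choose first $k$, then $l$, then $m$, so large that
$$\int_X\sup_{t\in[a,b]}\big|e^{-\phi^\e_t}-e^{-(1-\e)\phi_t-\e\rho}\big|\,d\mu\leq\e .$$
Since $\sup v_j^l$ decreases to $\sup v_j$, we can also arrange that $\phi_t^\e\leq1$ for $t\in[a,b]$. With \eqref{linear} this proves (iii).
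\end{proof}

Let $F_\e(t)=-\log\int_Xe^{-\phi^\e_t}d\mu$, and put $\mu^\e_t=e^{F_\e(t)-\phi^\e_t}\mu$ and $h_t=\dot\phi^\e_t-F_\e'(t)$. By (ii) we may differentiate under the integral sign. Thus $F_\e$ is $C^2$ and
\begin{equation}\label{derivs}
\partial_t\mu^\e_t=-h_t\mu^\e_t,\qquad\int h_t\,d\mu_t^\e=0,\qquad F_\e''=\int(\ddot\phi^\e_t-h_t^2)\,d\mu^\e_t .
\end{equation}
By (iii), for a constant $C$ independent of $\e$,
\begin{equation}\label{close}
|F_\e-F|\leq C\e\quad\textup{on }[a,b].
\end{equation}

The divergence of a $(1,0)$-vector field $\xi$ with respect to a measure with weight $w$ is
$$\dv\xi=\sum_j\partial_j\xi^j-\xi w .$$
This expression does not depend on the coordinates. The following lemma is Berndtsson's computation \cite{br}, arranged so that only compactly supported vector fields occur.

\begin{lemma}\label{bochner}
Fix $\e$, $t\in[a,b]$, $\kappa>0$ and a complete K\"ahler metric $\omega'$ on $U_\e$. There is a smooth compactly supported $(1,0)$-vector field $\xi$ on $U_\e$ such that
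$$\int|\dv\xi-h_t|^2d\mu^\e_t<\kappa,\qquad\int\big(\e|\xi|^2_\omega+|\bar\partial\xi|_{\omega'}^2\big)d\mu^\e_t<F_\e''(t)+\kappa,$$
where the divergence is taken with respect to $\mu^\e_t$.
\end{lemma}

\begin{proof}
Let $w$ be the weight of $\mu^\e_t$, and let $\|\cdot\|$ be the $L^2$ norm defined by $\omega'$ and $\mu^\e_t$. Given a smooth compactly supported $\xi$, let $\xi^\flat$ be the $(0,1)$-form that corresponds to it under $\omega'$. Then $\bar\partial^*\xi^\flat=-\dv\xi$. We regard $\xi^\flat$ as an $(n,1)$-form with values in the anticanonical bundle, equipped with the metric $e^{-w}$. The Bochner--Kodaira identity reads
$$\|\dv\xi\|^2+\|\bar\partial\xi^\flat\|^2=\int\sum w_{j\bar k}\xi^j\bar\xi^k\,d\mu^\e_t+\|\bar\partial\xi\|^2 .$$
Evaluating Proposition \ref{approx}(i) on the vector $\partial_s+\xi$ gives
$$\ddot\phi^\e_t+2\re(\xi h_t)+\sum w_{j\bar k}\xi^j\bar\xi^k\geq\e|\xi|^2_\omega .$$
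We integrate this, using $\int\xi h_t\,d\mu^\e_t=-\int h_t\dv\xi\,d\mu^\e_t$, the identity above and \eqref{derivs}. The result is
\begin{equation}\label{key}
\e\int|\xi|_\omega^2\,d\mu^\e_t+\|\bar\partial\xi\|^2\leq F_\e''(t)+\|\dv\xi-h_t\|^2+\|\bar\partial\xi^\flat\|^2 .
\end{equation}

We have to make the last two terms small. The density of $\mu^\e_t$ is locally bounded below on $\Xr$. Hence a holomorphic function in $L^2(U_\e,\mu^\e_t)$ extends to $\Xr$, then to $X$ by normality, and so it is constant. Therefore $h_t$ is orthogonal to $\ker\bar\partial$, and $-h_t=\lim\bar\partial^*f_j$ for some $(0,1)$-forms $f_j\in\textup{Dom}\,\bar\partial^*$. Projecting $f_j$ onto the closure of the range of $\bar\partial$ does not change $\bar\partial^*f_j$, so we may assume $\bar\partial f_j=0$. As $\omega'$ is complete, smooth compactly supported forms are dense in $\textup{Dom}\,\bar\partial\cap\textup{Dom}\,\bar\partial^*$ for the graph norm \cite[Chapter VIII, \S3]{de3}. This gives $\xi$ with $\|\dv\xi-h_t\|^2+\|\bar\partial\xi^\flat\|^2<\kappa$.
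\end{proof}

A Zariski open subset of a compact K\"ahler manifold carries a complete K\"ahler metric \cite{de1}. So the lemma shows that $F''_\e\geq0$ on $[a,b]$, and by \eqref{close} we recover the known convexity theorem.

\begin{corollary}\label{convex}
$F$ is convex.
\end{corollary}

\section{The equality case}

\begin{theorem}\label{rigidity}
Suppose $F$ is affine. Then there is a unique $\xi\in\mathfrak h$ whose flow satisfies $(g_s)_*\mu_t=\mu_{t+2\re s}$ whenever both sides are defined. Moreover, over $\Xr$,
$$\iota_{\partial_s+\xi}\big(\chi+[\Delta]+dd^c_{s,x}\phi_{2\re s}\big)=0 .$$
\end{theorem}

Replacing $\phi_t$ by $\phi_t-F(t)$, we assume that $F=0$. The weight $w_t$ of $\mu_t=e^{-\phi_t}\mu$ is then psh in $(s,x)$, and $\dot w_t=\dot\phi_t$. For $\xi\in\mathfrak h$, let $\dv_t\xi\in L^1_{\textup{loc}}(\Xr)$ be the divergence with respect to $\mu_t$. We have
\begin{equation}\label{divdiff}
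\dv_t\xi-\dv_{t'}\xi=\xi(\phi_{t'}-\phi_t),
\end{equation}
so $(t,\xi)\to\dv_t\xi$ is continuous with values in distributions.

We split the argument into three lemmas. The first concerns a single measure.

\begin{lemma}\label{cone}
If $\xi\in\mathfrak h$ and $\dv_t\xi$ is real and non-negative, then $\xi=0$.
\end{lemma}

\begin{proof}
Let $g_s$ be the flow of $\xi$, and let $\ell_s$ be the logarithm of the density of $g_s^*\mu_t$ with respect to $\mu_t$. Locally $\ell_s=w_t-w_t\circ g_s+\log|\textup{Jac}\,g_s|^2$. This is a smooth function of $s$ with values in distributions on $\Xr$, and
\begin{equation}\label{ell}
\partial_s\ell_s=(\dv_t\xi)\circ g_s .
\end{equation}
By hypothesis $\ell_s\geq0$ for real $s>0$. Since $g_s^*\mu_t$ and $\mu_t$ are both probability measures, $\ell_s=0$ for these $s$. Hence $\dv_t\xi=0$. By \eqref{ell}, $g_s$ then preserves $\mu_t$ for every $s\in\mathbb C$.

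Thus $w_t\circ g_s=w_t+\log|\textup{Jac}\,g_s|^2$, so $w_t$ is harmonic along almost every orbit $s\to g_s(x)$. Put $q=\rho-\phi_t$. Then $w_t+q$ is the weight of $e^{-\rho}\mu$, whose Ricci current dominates $2\omega$. Therefore, for almost every $x$,
$$\partial_s\partial_{\bar s}\,q(g_s(x))\geq2|\xi|^2_\omega(g_s(x))$$
as distributions on $\mathbb C$. By \eqref{dominant} we have $q\in L^1(\mu_t)$, and $\int q\circ g_s\,d\mu_t$ does not depend on $s$. Test the inequality against a non-negative function in $C_c^\infty(\mathbb C)$ and integrate over $x$. By Fubini's theorem the left side gives zero, so $\int|\xi|_\omega^2\,d\mu_t=0$.
\end{proof}

From now on $I$ is an open interval with $\bar I\subset(a,b)$ and $[a,b]\subset(\alpha,\beta)$.

\begin{lemma}\label{field}
There is a map $t\to\xi_t$ in $L^2(I,\mathfrak h)$ such that
\begin{equation}\label{transport}
\dot\phi_t=\dv_t\xi_t\quad\textup{for almost every }t\in I .
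\end{equation}
\end{lemma}

\begin{proof}
The convex function $F_\e$ is bounded by $C\e$ on $[a,b]$, by \eqref{close}. Hence $F_\e'=O(\e)$ on $\bar I$, and
\begin{equation}\label{second}
\int_IF''_\e\,dt\leq C\e .
\end{equation}

\emph{Step 1: fixed $\e$.} Choose a complete K\"ahler metric $\tilde\omega$ on $U_\e$ and apply Lemma \ref{bochner} with $\omega'=\omega+\kappa\tilde\omega$. For a fixed compactly supported $\xi$, the two inequalities in that lemma are open conditions on $t$. By compactness of $\bar I$ we obtain vector fields $\xi^{\e,\kappa}_t$, piecewise constant in $t$, that satisfy them for all $t\in I$. For $f\in C^\infty_c(I\times\Xr)$, integration by parts and \eqref{derivs} give
$$\int_I\int(\partial_tf+\xi_t^{\e,\kappa}f)\,d\mu^\e_tdt=\int_I\int f\,(h_t-\dv\xi^{\e,\kappa}_t)\,d\mu^\e_tdt=O(\sqrt\kappa).$$
As $\kappa\to0$, a subsequence of $\xi^{\e,\kappa}$ converges weakly in $L^2(d\mu^\e_tdt)$, with norms taken with respect to $\omega$, to some $\xi^\e$. Also $\omega'\to\omega$ uniformly on compact subsets of $U_\e$. By lower semicontinuity and \eqref{second},
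\begin{equation}\label{bounds}
\int_I\int_{U_\e}\big(\e|\xi^\e_t|_\omega^2+|\bar\partial\xi^\e_t|_\omega^2\big)d\mu^\e_tdt\leq C\e,\qquad\int_I\int(\partial_tf+\xi^\e_tf)\,d\mu^\e_tdt=0 .
\end{equation}
Here $\bar\partial$ acts in the space variable, in the sense of distributions on $I\times U_\e$.

Write $\mu^\e_t=R_\e^2\,\mu$ and $\mu_t=R^2\mu$ with $R_\e,R\geq0$. By Proposition \ref{approx}(iii), $R_\e\geq c>0$ uniformly in $\e$. So $\xi^\e$ and $\bar\partial\xi^\e$ are locally square integrable on $I\times\Xr$ for the Lebesgue measure. A $\bar\partial$-equation between $L^2_{\textup{loc}}$ forms extends across analytic sets \cite[Chapter VIII, \S7]{de3}. Thus $\bar\partial\xi^\e$ in \eqref{bounds} is the distributional derivative on all of $I\times\Xr$.

\emph{Step 2: $\e\to0$.} By \eqref{bounds}, both $\xi^\e$ and $R_\e\xi^\e$ are bounded in $L^2(d\mu\,dt)$, and $\bar\partial\xi^\e\to0$ in $L^2_{\textup{loc}}(I\times\Xr)$. Along a subsequence, $\xi^\e$ converges weakly in $L^2(d\mu\,dt)$ to some $\xi$ with $\bar\partial\xi=0$. Then $\xi_t\in\mathfrak h$ for almost every $t$. Since $\mathfrak h$ is finite dimensional, $\xi\in L^2(I,\mathfrak h)$.

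By Proposition \ref{approx}(iii), $R_\e\to R$ strongly in $L^2(d\mu\,dt)$. Hence $R_\e\xi^\e\to R\xi$ weakly in $L^1$, and then weakly in $L^2$ because this sequence is bounded there. It follows that $R_\e^2\xi^\e\to R^2\xi$ weakly in $L^1$, and the identity in \eqref{bounds} passes to the limit. In coordinates, the density $m=e^{-w}$ therefore satisfies
\begin{equation}\label{continuity}
\partial_tm+\sum_j\partial_j(\xi^j_tm)=0 .
\end{equation}

\emph{Step 3: division by $m$.} Let $m_\kappa$ be a mollification of $m$ in the space variable. By \eqref{continuity} it is absolutely continuous in $t$. By Friedrichs' commutator lemma,
$$\partial_tm_\kappa+\sum_j\partial_j(\xi_t^jm_\kappa)\to0\quad\textup{in }L^1_{\textup{loc}}\textup{ as }\kappa\to0 .$$
Indeed, this holds in the space variable for almost every $t$, with norms bounded by $C\|\xi_t\|$. As $w$ is locally bounded above, $m_\kappa\geq c>0$ locally. Dividing by $m_\kappa$ gives $(\partial_t+\xi_t)\log m_\kappa+\sum_j\partial_j\xi_t^j\to0$. Moreover $\log m_\kappa\to-w_t$ in $L^1_{\textup{loc}}$ for each $t$, with norms bounded uniformly in $t$. In the limit we get $\dot w_t+\xi_tw_t=\sum_j\partial_j\xi^j_t$, which is \eqref{transport}.
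\end{proof}

\begin{lemma}\label{constant}
The vector field $\xi_t$ is independent of $t$, and $\partial_s+\xi$ lies in the kernel of $dd^c_{s,x}w$.
\end{lemma}

\begin{proof}
Let $I'\subset I$ be the set of full measure on which \eqref{transport} holds. We first show that $\xi_t$ is bounded on $I'$. Otherwise there are $t_k\in I'$ with $t_k\to t_0\in\bar I$, $\|\xi_{t_k}\|\to\infty$ and $\xi_{t_k}/\|\xi_{t_k}\|\to\zeta\neq0$. Since $\dot\phi_t$ is bounded in $L^1$, \eqref{transport} gives $\dv_{t_0}\zeta=0$. This contradicts Lemma \ref{cone}.

Next we show that $\xi_t$ is Lipschitz on $I'$. For $t<t'$ in $I'$, \eqref{divdiff} and \eqref{transport} give
$$\dv_t(\xi_{t'}-\xi_t)=(\dot\phi_{t'}-\dot\phi_t)+\xi_{t'}(\phi_{t'}-\phi_t).$$
The first term on the right is non-negative, and the second is $O(t'-t)$ as a distribution. Suppose $\|\xi_{t'}-\xi_t\|/(t'-t)$ is unbounded. Dividing by $\|\xi_{t'}-\xi_t\|$ and passing to a limit, we find $t_0\in\bar I$ and $\zeta\neq0$ with $\dv_{t_0}\zeta\geq0$. This again contradicts Lemma \ref{cone}.

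So we may assume that $\xi_t$ is Lipschitz on $I$. The entries $\ddot w,\dot w_j,\dot w_{\bar k},w_{j\bar k}$ of the complex Hessian of $w$ are measures, and the first derivatives of $w$ are in $L^1_{\textup{loc}}$. We differentiate the equation $\dot w+\sum\xi^jw_j=\sum\partial_j\xi^j$ with respect to $\bar z_k$ and $t$:
\begin{equation}\label{kernel}
\dot w_{\bar k}+\sum_j\xi^jw_{j\bar k}=0,\qquad\ddot w+\sum_j\xi^j\dot w_j=\dv_t\dot\xi_t .
\end{equation}
The product rule in $t$ is justified by mollifying $\xi_t$, since the mollifications converge uniformly and their derivatives converge boundedly almost everywhere.

By \eqref{kernel}, the complex Hessian of $w$ evaluated on $\partial_s+\xi_t$ equals $\dv_t\dot\xi_t$. Since $w$ is psh, this is non-negative. Lemma \ref{cone} gives $\dot\xi_t=0$ for almost every $t$. Hence $\xi_t$ is constant, and \eqref{kernel} becomes the statement about the kernel.
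\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
By Lemma \ref{cone}, equation \eqref{transport} determines $\xi$. So the vector fields obtained on different intervals $I$ agree. The kernel statement follows from Lemma \ref{constant}, as $dd^c_{s,x}w=\chi+[\Delta]+dd^c_{s,x}\phi$. Finally, as in \eqref{ell},
$$\partial_s\log\frac{g_s^*\mu_{t+2\re s}}{\mu_t}=\big(\dv_{t+2\re s}\xi-\dot\phi_{t+2\re s}\big)\circ g_s .$$
The logarithm is real, continuous in $s$ as a distribution, and zero at $s=0$. Hence the identity $(g_s)_*\mu_t=\mu_{t+2\re s}$ is equivalent to \eqref{transport}. This proves both existence and uniqueness.
\end{proof}

\section{Uniqueness of twisted K\"ahler--Einstein currents}

We return to the decomposition $\chi=\theta+\eta$. The class $\{\chi\}$ is big, being the sum of a big and a pseudoeffective class. If $t\to u_t$ is a subgeodesic in $\PSH(X,\theta)$, then $\phi_t=u_t+\psi$ is a subgeodesic in $\PSH(X,\chi)$, with $F(t)=\cL(u_t)$. So, provided $\cL(V_\theta)$ is finite, Corollary \ref{convex} shows that $\cD$ is convex and continuous along the geodesics in (E3).

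For $g\in G$ we have $g^*\theta=\theta+dd^cf_g$ with $f_g\in C^\infty(Y)$, since $G$ is connected. The map $u\to g^*u:=u\circ g+f_g$ is an order preserving bijection of $\PSH(X,\theta)$. By \eqref{cocycle} it changes $AM$ by a constant, and we normalize $f_g$ so that this constant is zero. In this way $G$ acts on $(\cE^1,d_1)$ by isometries.

The measures $g^*(e^{-\psi}\mu)$ and $e^{-f_g-\psi}\mu$ have the same Ricci current. Pluriharmonic functions on $\Xr$ are constant, because $X$ is compact and normal. So there is a real number $\Fut(g)$ with $g^*(e^{-\psi}\mu)=e^{\Fut(g)-f_g-\psi}\mu$. It follows that $G$ preserves the set of KE potentials, and that
\begin{equation}\label{futaki}
\cD(g^*u)=\cD(u)+\Fut(g).
\end{equation}
In particular, $\Fut=0$ if $\cD$ is bounded below.

The next lemma is standard \cite{bbgz,dz1}. We write $\mu_u=e^{\cL(u)-u-\psi}\mu$, so that \eqref{KE} reads $\theta_u^n=\vol\{\theta\}\,\mu_u$.

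\begin{lemma}\label{minimizer}
A function $u\in\cE^1$ is a KE potential if and only if $\cD(u)=\inf_{\cE^1}\cD>-\infty$.
\end{lemma}

\begin{proof}
Let $u$ be a KE potential, and let $u_t$ be the geodesic from $u$ to a potential $v$ with minimal singularities. As $|u_t-u|\leq Ct$, we have $\cL(u_t)-\cL(u)=\int(u_t-u)d\mu_u+O(t^2)$. With (E1) this gives $\cD(u_t)\geq\cD(u)-O(t^2)$, and convexity yields $\cD(v)\geq\cD(u)$. For general $v\in\cE^1$, apply this to $\max(v,V_\theta-l)$ and let $l\to\infty$.

Conversely, let $u$ be a minimizer and $f\in C(Y)$. The function $t\to\cL(u+tf)-AM(P(u+tf))$ is at least $\cD(P(u+tf))$, so it has a minimum at $t=0$. By \cite[Section 4]{bbgz}, the derivative of $AM(P(u+tf))$ at $0$ is $\vol\{\theta\}^{-1}\int f\theta_u^n$. Hence $\theta_u^n=\vol\{\theta\}\mu_u$. By Theorem \ref{DK} and H\"older's inequality, $\mu_u$ has $L^p$ density on $Y$ for some $p>1$. So $u$ has minimal singularities by \cite[Theorem B]{begz}.
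\end{proof}

\begin{theorem}\label{uniqueness}
Suppose a twisted KE current exists. Then $G$ acts transitively on the set of such currents, and $\mathfrak g$ is reductive. If $\mathfrak g\neq0$, then the KE potentials with $AM=0$ form an unbounded subset of $(\cE^1,d_1)$.
\end{theorem}

\begin{proof}
Let $u_0,u_1$ be KE potentials and $u_t$ the geodesic joining them. By Lemma \ref{minimizer} and convexity, $\cD(u_t)$ is constant, so $\cL(u_t)$ is affine. Let $\xi$ be the vector field that Theorem \ref{rigidity} gives for $\phi_t=u_t+\psi$. Then $\partial_s+\xi$ lies in the kernel of
$$(\theta+dd^c_{s,x}u)+\eta_\psi+[\Delta].$$
All three summands are positive, so by the Cauchy--Schwarz inequality $\partial_s+\xi$ lies in the kernel of each. The last two are pulled back from $X$, hence $\xi\in\mathfrak g$. By continuity at the endpoints,
\begin{equation}\label{endpoints}
(g_{1/2})_*\mu_{u_0}=\mu_{u_1},\qquad(g_{iy})_*\mu_{u_0}=\mu_{u_0}\quad\textup{for }y\in\mathbb R .
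\end{equation}
Taking Ricci currents in the first identity gives $g_{1/2}^*\theta_{u_1}=\theta_{u_0}$. This proves transitivity.

Let $K\subset G$ be the stabilizer of $\mu_{u_0}$, and let $\dv$ be the divergence with respect to this measure. By \eqref{ell}, the Lie algebra $\mathfrak k$ of $K$ consists of those $\xi\in\mathfrak g$ with $\re\dv\xi=0$. Lemma \ref{cone}, applied to a constant subgeodesic, shows that $\dv$ is injective on $\mathfrak h$. Hence $\mathfrak k\cap i\mathfrak k=0$. By \eqref{endpoints}, the smooth map $i\mathfrak k\times K\to G$, $(\xi,k)\to\exp(\xi)k$, is onto. Sard's theorem gives $\dim_{\mathbb R}\mathfrak g\leq2\dim_{\mathbb R}\mathfrak k$. Therefore $\mathfrak g=\mathfrak k\oplus i\mathfrak k$.

Now take any $\xi\in i\mathfrak k$, with flow $g_s$. The measure $(g_s)_*\mu_{u_0}$ depends only on $t=2\re s$. It equals $e^{-v_t-\psi}\mu$ for a KE potential $v_t$ with $\cL(v_t)=0$. Its weight is psh in $(s,x)$, so $t\to v_t(x)$ is convex on $\mathbb R$ for almost every $x$. Also $\dot v_0=\dv\xi$. This function is bounded, since $v_0-v_{-1}\leq\dot v_0\leq v_1-v_0$ and all $v_t$ have minimal singularities. Thus $\int|\dv\xi|^2d\mu_{u_0}$ defines a $K$-invariant inner product on $\mathfrak k$. So $\mathfrak k$ is a compact Lie algebra and $\mathfrak g$ is reductive.

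Finally, $AM(v_t)=-\inf\cD$ does not depend on $t$. If the KE potentials with $AM=0$ are $d_1$-bounded, then by (E2) the convex functions $t\to v_t(x)$ are bounded above on $\mathbb R$. They are then constant, so $\dv\xi=0$ and $\xi=0$. As $\xi\in i\mathfrak k$ was arbitrary, $\mathfrak g=0$.
\end{proof}

\section{Geodesic rays and divisorial stability}

Let $\cE^1_0=\{u\in\cE^1:AM(u)=0\}$. For a subgroup $H\subset G$ we set
$$d_H(u)=\inf_{g\in H}d_1(V_\theta,g^*u),\qquad\|E\|_H=\liminf_{t\to\infty}\frac{d_H(r^E_t-tS(E))}t .$$
The function $d_H$ is $H$-invariant and $1$-Lipschitz. We say that $\cD$ is \emph{$H$-coercive} if $\cD\geq\e d_H-C$ on $\cE_0^1$ for some $\e,C>0$. It suffices to check this on potentials with minimal singularities. Indeed, the cutoffs $\max(u,V_\theta-l)$ converge to $u$ in $d_1$, and $\cD$ converges along them.

\begin{proposition}\label{criterion}
$\cD$ is $H$-coercive if and only if $\Fut|_H=0$ and there is $\e>0$ such that
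\begin{equation}\label{stable}
A_\psi(E)-S(E)\geq\e\|E\|_H\quad\textup{for all }E .
\end{equation}
In this case a twisted KE current exists.
\end{proposition}

Producing a destabilizing ray from a failure of coercivity is the strategy of \cite{bbj}, and \cite{dz1} carries it out in big classes with Legendre transforms. Here we must also keep the ray away from the orbit $H^*V_\theta$. This requires the segments to converge in $d_1$, which we will deduce from \eqref{stable} itself.

\begin{proof}
Suppose $\cD$ is $H$-coercive. Then $\Fut=0$ by \eqref{futaki}. By \eqref{slope} and Lemma \ref{divisor}(i), $\cD(r^E_t)\leq t(A_\psi(E)-S(E))+C$, which gives \eqref{stable}. A minimizing sequence for $\cD$ in $\cE^1_0$ can be moved by $H$ into a $d_1$-bounded set. By (E1), (E2) and Theorem \ref{DK}, a subsequence converges in $L^1$ to a minimizer. This is a KE potential by Lemma \ref{minimizer}.

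Now assume that $\Fut|_H=0$ and \eqref{stable} holds, but $\cD$ is not $H$-coercive. For $u\in\cE^1$, Lemma \ref{divisor}(ii) gives
$$(1+c)\nu(u,E)=(1+c)\sigma(E)\leq S(E)\leq A_\psi(E).$$
By \eqref{val} and Theorem \ref{DK}, $\cL$ is finite and $L^1$-continuous on $\cE^1$. In particular $\cD$ is bounded on $d_1$-bounded sets.

\emph{Step 1: construction of a ray.} There are $u^j\in\cE^1_0$ with minimal singularities such that $\cD(u^j)\leq d_H(u^j)/j-j$. After moving $u^j$ by $H$, we have $l_j:=d_1(V_\theta,u^j)\leq d_H(u^j)+1$. Necessarily $l_j\to\infty$. Let $[0,l_j]\ni t\to u^j_t$ be the unit speed geodesic from $V_\theta$ to $u^j$. By (E3), convexity and the triangle inequality,
\begin{equation}\label{segments}
AM(u^j_t)=0,\qquad\cL(u^j_t)\leq|\cL(V_\theta)|+t/j,\qquad d_H(u^j_t)\geq t-1 .
\end{equation}
Put $M_j=\sup u^j/l_j$. These numbers are bounded by (E2). They are at least $1/2$, because both $V_\theta$ and $u^j$ lie at distance $M_jl_j$ from $V_\theta+M_jl_j$. As in \cite[Theorem 1]{da1}, we have $\sup u^j_t=M_jt$. Indeed, the envelope definition of the geodesic and convexity in $t$ give
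$$u^j-M_j(l_j-t)\leq u^j_t\leq M_jt .$$

After passing to a subsequence, $M_j\to M\geq1/2$, and the complexified segments converge in $L^1_{\textup{loc}}$ to a subgeodesic $(0,\infty)\ni t\to u_t$. By convexity the curves $t\to u_t^j\in L^1$ are locally uniformly Lipschitz, so $u^j_t\to u_t$ in $L^1$ for every $t>0$. Hence
\begin{equation}\label{ray}
\sup u_t=Mt,\qquad AM(u_t)\geq0,\qquad\cL(u_t)\leq|\cL(V_\theta)| .
\end{equation}

\emph{Step 2: its Legendre transform.} Let $\hat u_\tau=\inf_{t>0}(u_t-t\tau)$. The curve $u_t-Mt$ is convex and bounded above, so it decreases in $t$. Its supremum over $Y$ is $0$ for every $t$, so its limit at infinity is not identically $-\infty$. It follows that $\hat u_\tau$ is a non-positive element of $\PSH(X,\theta)$ for $\tau\leq M$, and $\hat u_\tau=-\infty$ for $\tau>M$.

Since $u_t-Mt\leq V_\theta$ and $AM(u_t-Mt)\geq-Mt$, we have $\lim_{t\to0}u_t=V_\theta$ almost everywhere. So $\hat u_\tau$ increases to $V_\theta$ almost everywhere as $\tau\to-\infty$. By Theorem \ref{DK} and \eqref{val}, there are $\tau_0<0$ and $c_1\in(0,1)$ with
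\begin{equation}\label{low}
\nu(\hat u_{\tau_0},E)\leq(1-c_1)A_\psi(E)\quad\textup{for all }E .
\end{equation}
On the other hand, let $0<\kappa<c_1/2$. From $u_t\geq\hat u_\kappa+t\kappa$ and \eqref{ray} we get $\cL(\hat u_\kappa)=-\infty$. By \eqref{val} there is a divisor $E=E_\kappa$ with
\begin{equation}\label{high}
p:=\nu(\hat u_\kappa,E)\geq(1-\kappa)A_\psi(E).
\end{equation}

\emph{Step 3: comparison with the ray of $E$.} The function $\tau\to\nu(\hat u_\tau,E)$ is convex on $(-\infty,M]$. Let $q$ be the slope of a supporting line at $\kappa$. By \eqref{low} and \eqref{high},
$$q\geq\frac{c_1}{2(1-\tau_0)}A_\psi(E)>0 .$$
For $\tau\leq M$ we have $\hat u_\tau\leq P^E_{p+q(\tau-\kappa)}$. Taking inverse Legendre transforms gives
$$u_t\leq v_t:=r^E_{t/q}+t(\kappa-p/q).$$
Using \eqref{slope}, \eqref{high} and the lower bound for $q$, we find a constant $C_1$, independent of $\kappa$, such that
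\begin{equation}\label{squeeze}
0\leq AM(u_t)\leq AM(v_t)=t\Big(\kappa+\frac{S(E)-p}q\Big)\leq t\Big(C_1\kappa-\frac{A_\psi(E)-S(E)}q\Big)\leq C_1\kappa t .
\end{equation}
As $\kappa$ can be arbitrarily small, $AM(u_t)=0$. By (E4), $u^j_t\to u_t$ in $d_1$, and \eqref{segments} gives $d_H(u_t)\geq t-1$.

Since $u_t\leq v_t$, we have $d_1(u_t,v_t-AM(v_t))\leq2AM(v_t)\leq2C_1\kappa t$. Also $v_t-AM(v_t)=r^E_{t/q}-(t/q)S(E)$. Therefore
$$\|E\|_H\geq(1-2C_1\kappa)\,q,\qquad\textup{while}\qquad A_\psi(E)-S(E)\leq C_1\kappa\,q$$
by \eqref{squeeze}. For small $\kappa$ this contradicts \eqref{stable}.
\end{proof}

\begin{theorem}\label{ytd}
The following are equivalent: \textup{(i)} a twisted KE current exists; \textup{(ii)} $\cD$ is $G$-coercive; \textup{(iii)} $\Fut=0$ and \eqref{stable} holds with $H=G$ for some $\e>0$.
\end{theorem}

\begin{proof}
By Proposition \ref{criterion} we only need to show that (i) implies (ii). Given Theorem \ref{uniqueness}, we can follow the argument of \cite{dr,da2}.

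Let $u_0\in\cE^1_0$ be a KE potential, and put $d(u)=\inf_{g\in G}d_1(u_0,g^*u)$. This differs from $d_G$ by a bounded amount. By Lemma \ref{minimizer} and \eqref{futaki}, $\cD$ is $G$-invariant and attains its minimum at $u_0$. If (ii) fails, there are $u^j\in\cE^1_0$ with minimal singularities such that
$$0\leq\cD(u^j)-\cD(u_0)<(d(u^j)-1)/j .$$
In particular $d(u^j)>1$. After moving $u^j$ by $G$, we have $d_1(u_0,u^j)\leq d(u^j)+1/2$. Let $v_j\in\cE^1_0$ be the point at distance $1$ from $u_0$ on the geodesic to $u^j$. Then $d(v_j)\geq1/2$, and $\cD(v_j)\leq\cD(u_0)+1/j$ by convexity.

A subsequence of $v_j$ converges in $L^1$ to some $v\in\cE^1$ with $AM(v)\geq0$. By Theorem \ref{DK}, $\cL(v)=\lim\cL(v_j)=\cD(u_0)$. Since $\cD(v)\geq\cD(u_0)$, it follows that $AM(v)=0$ and that $v$ is a minimizer. By (E4), $v_j\to v$ in $d_1$, so $d(v)\geq1/2$. But $v$ is a KE potential, so $d(v)=0$ by Theorem \ref{uniqueness}. This is a contradiction.
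\end{proof}

\begin{theorem}\label{delta}
We have $\delta_\psi>1$ if and only if a twisted KE current exists and $\mathfrak g=0$. If such a current exists and $\mathfrak g\neq0$, then $\delta_\psi=1$. If $\eta_\psi$ dominates a K\"ahler form on some non-empty open set, then \eqref{KE} is solvable if and only if $\delta_\psi>1$, and the solution is unique.
\end{theorem}

\begin{proof}
Write $\|E\|$ for $\|E\|_H$ with $H$ trivial. Since $r^E_t\geq V_\theta$, \eqref{slope} gives $\|E\|\leq2S(E)$. Since $\sup(r^E_t-tS(E))=t(T(E)-S(E))$, (E2) and Lemma \ref{divisor}(ii) give $\|E\|\geq cS(E)$, with $c>0$ independent of $E$. By Proposition \ref{criterion}, $\delta_\psi>1$ is therefore equivalent to coercivity of $\cD$ with respect to the trivial group.

If this holds, then a twisted KE current exists, and the minimizers of $\cD$ in $\cE^1_0$ form a bounded set. So $\mathfrak g=0$ by Theorem \ref{uniqueness}. Conversely, suppose a twisted KE current exists. Theorem \ref{ytd} gives $\delta_\psi\geq1$ in all cases, and $\delta_\psi>1$ if $\mathfrak g=0$. This proves the first two statements.

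Lastly, if $\eta_\psi$ dominates a K\"ahler form on a non-empty open set, then every $\xi\in\mathfrak g$ vanishes on that set, so $\mathfrak g=0$. The last statement now follows from the first one and Theorem \ref{uniqueness}.
\end{proof}

\end{document}
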